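# The endpoint bilinear restriction theorem in arbitrary codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bak, Lee and Lee proved the bilinear extension estimate $L^2\times L^2\to L^q$ for curved $d$-dimensional surfaces of codimension $k$ when $q>q_0=\frac{d+3k}{d+k}$. We prove it at the endpoint $q=q_0$, under weaker hypotheses, and with $L^{q_0}$ replaced by the smaller Lorentz space $L^{q_0,1}$. Both Lorentz indices are optimal. The proof combines a bilinear dispersive estimate with an almost orthogonality lemma for operators.

## 1. Introduction

### 1.1. Known results

Let $d>k\ge1$, and let $\Phi=(\varphi_1,\dots,\varphi_k)$ be smooth near two closed cubes $K_1,K_2\subset\mathbb R^d$. Put
$$\mathcal E_jf(x,t)=\int_{K_j}e^{2\pi i(x\cdot\xi+t\cdot\Phi(\xi))}f(\xi)\,d\xi,\qquad (x,t)\in\mathbb R^d\times\mathbb R^k,$$
and consider the estimate
$$\|\mathcal E_1f\,\mathcal E_2g\|_{L^q}\le C\|f\|_p\|g\|_p. \tag{1.1}$$
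For $\nu_j\in K_j$, $\nu\in\{\nu_1,\nu_2\}$ and $t\in\mathbb R^k\setminus\{0\}$, write
$$\mathbf D=D\Phi(\nu_2)-D\Phi(\nu_1),\qquad H=\sum_l t_l\nabla^2\varphi_l(\nu).$$
The main theorem of Bak, Lee and Lee [1, Theorem 1.1] assumes that, for all such choices,
$$\det H\ne0,\qquad \det(\mathbf DH^{-1}\mathbf D^T)\neq0. \tag{1.2}$$
It gives (1.1) for $q>q_0=\frac{d+3k}{d+k}$ and $\frac1p+\frac{q_0}{2q}<1$. They allow equality in the last condition when $q\ge2$. They also consider the weaker hypothesis
$$\operatorname{rank}\mathbf D=k,\qquad \text{the form } H \text{ is nondegenerate on }\ker\mathbf D. \tag{1.3}$$
Under (1.3) they prove the case $(p,q)=(2,q_0)$ on cubes of side $R$, with a loss of $R^\varepsilon$ [1, Theorem 1.2].

For hypersurfaces, the range $q>q_0$ is due to Wolff [17] for the cone and Tao [14] for the paraboloid. Vargas [16] and S. Lee [9] treated curvatures of different signs; see also [2, 4, 11].

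The endpoint has been obtained for special hypersurfaces. Tao [13] proved it for the cone, with extensions by J. Lee [7] to variable coefficients and by Temur [15] to mixed norms. The elliptic paraboloid is treated in preprints of J. Lee [8] and Yang [18]. To my knowledge the endpoint has remained open for the sphere, for hyperbolic paraboloids, and for the surfaces of [1] with $d>k\ge2$.

### 1.2. New results

Let $\Sigma_1,\Sigma_2\subset\mathbb R^n$ be smooth embedded submanifolds of codimensions $k_1,k_2\ge1$, with surface measures $\sigma_j$. Let $S_j\subset\Sigma_j$ be compact, and set
$$\mathcal E_jf(z)=\int_{S_j}e^{2\pi iz\cdot\zeta}f(\zeta)\,d\sigma_j(\zeta),\qquad k=\frac{k_1+k_2}2,\qquad m=n-2k.$$
For graphs this agrees with the earlier definition, up to a harmless Jacobian.

For $(\zeta_1,\zeta_2)\in S_1\times S_2$, let $T_j$ be the tangent space of $\Sigma_j$ at $\zeta_j$, and let $V=T_1\cap T_2$. If $\gamma$ parametrizes $\Sigma_j$ with $\gamma(0)=\zeta_j$, the second fundamental form in the direction $x\in T_j^\perp$ is
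$$\mathrm{II}_j^x\big(D\gamma(0)u,D\gamma(0)u'\big)=x\cdot D^2\gamma(0)(u,u').$$
Fix an integer $\kappa\ge1$. We assume the following at every point of $S_1\times S_2$.

* **(T)** $T_1^\perp\cap T_2^\perp=\{0\}$. Thus $\dim V=m$.
* **(C)** For $j=1,2$ and every nonzero $x\in T_j^\perp$, the restriction of $\mathrm{II}_j^x$ to $V\times V$ has rank at least $\kappa$.

**Theorem 1.** *Assume (T) and (C), and let $q_0=\dfrac{\kappa+4k}{\kappa+2k}$. Then*
$$\|\mathcal E_1f\,\mathcal E_2g\|_{L^{q_0,1}(\mathbb R^n)}\le C\|f\|_{L^2(S_1)}\|g\|_{L^2(S_2)}.$$
*In particular, the estimate holds in $L^{q_0}$.*

*If $\kappa=m$ and each $S_j$ has nonempty interior in $\Sigma_j$, then $L^{q_0,1}$ cannot be replaced by $L^{q,\infty}$ with $q<q_0$, nor by $L^{q_0,s}$ with $s<1$.*

**Corollary 2.** *In the setting of §1.1, assume (1.2), or only (1.3). Then (1.1) holds whenever*
$$q\ge q_0=\frac{d+3k}{d+k},\qquad \frac1p+\frac{q_0}{2q}\le1 .$$
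*Among pairs with $p\le2$ or $q\ge q_0$, these are exactly the pairs for which (1.1) holds.*

Theorem 1 gives the endpoint $q_0=\frac{n+2}n$, $n\ge3$, for any two transversal compact pieces of the sphere. Corollary 2 gives the endpoint for hyperbolic paraboloids under (1.2), and for the complex quadrics of [1, Corollary 1.5]. The $L^{q_0,1}$ bound appears to be new even for the cone and the elliptic paraboloid.

The case $\kappa<m$ covers surfaces outside the scope of [1]. For instance, (1.3) never holds when $k\ge2$ and $d-k$ is odd, because the determinant of $H$ on $\ker\mathbf D$ is then an odd function of $t$.

The method also gives mixed norm estimates on the critical line.

**Theorem 3.** *Let $\Sigma_1,\Sigma_2\subset\mathbb R^d\times\mathbb R^k$ be smooth graphs over open subsets of $\mathbb R^d$, and assume (T) and (C). If $1<a<\infty$, $1<b\le2$ and $\frac ka=(k+\frac\kappa2)(1-\frac1b)$, then*
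$$\|\mathcal E_1f\,\mathcal E_2g\|_{L^a_t(\mathbb R^k;L^b_x(\mathbb R^d))}\le C\|f\|_2\|g\|_2.$$

Earlier mixed norm results are in [4, 10, 15, 18]. For the paraboloid in $\mathbb R^3$, Theorem 3 includes the critical case $L^{4/3}_tL^2_x$, which is left open in [18].

We do not treat the case $a=1$. Nor do we treat the range $p>2$, $q<q_0$ of (1.1), which is a different problem (see, for example, [12]).

### 1.3. Method

By duality we must bound the operator $B_F=\mathcal E_1^*F\mathcal E_2$ in terms of the function $F$. In §3 we show that $B_F$ and $B_G$ are almost orthogonal when $F$ and $G$ have separated supports. The geometric input is the transversality found by Tao [14] and extended to higher codimension in [1, §3]. One application of Cauchy–Schwarz takes the place of the two-ends counting in [17, 14] and the wave tables in [13].

We then cut $F$ along a sphere chosen according to its mass. The norm of $B_F$ is at most the *maximum* of the norms of the two pieces, plus an acceptable error, and this closes the estimate without loss. The choice of sphere follows the separator argument of computational geometry, as in [6]. The recursion on mass is in the spirit of Christ and Kiselev [5].

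The results used without proof are the Riesz–Thorin theorem (including its bilinear and mixed norm [3] forms), Lorentz space duality, and the Cotlar–Stein lemma.

## 2. Local setup

We write $\hat u(\zeta)=\int e^{-2\pi iz\cdot\zeta}u(z)\,dz$ and set
$$d_j=n-k_j,\qquad N=3n,\qquad \Omega=\{x\in\mathbb R^n:1\le|x|\le4\sqrt n\}.$$
Fix $(\zeta_1,\zeta_2)\in S_1\times S_2$. Parametrize $\Sigma_j$ near $\zeta_j$ as a graph,
$$\gamma_j(\xi)=\zeta_j+O_j(\xi,\phi_j(\xi)),\qquad \xi\in U_j.$$
Here $O_j$ is orthogonal, $\phi_j(0)=0$, and $U_j\subset\mathbb R^{d_j}$ is a small ball about $0$ near whose closure $\phi_j$ is smooth. For Theorem 3 we take $O_j$ to be the identity.

The hypotheses (T) and (C) enter the upper bounds only through the next lemma. For $\theta\in U_2$ define, on $U_1\times U_2\times\mathbb R^n$,
$$\Psi_\theta(\xi,\eta,x)=\big(\gamma_1(\xi)-\gamma_2(\eta),\ D\gamma_1(\xi)^Tx,\ D\gamma_2(\theta)^Tx\big).$$

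**Lemma 4.** *If $U_1,U_2$ are small enough, then*
$$\int_{U_1\times U_2\times\Omega}\big(1+\rho\,|\Psi_\theta(\xi,\eta,x)-(\omega,0,y)|\big)^{-N}\,d\xi\, d\eta\, dx\lesssim\rho^{-2n-\kappa}$$
*uniformly in $\rho\ge1$, $\theta\in U_2$, $\omega\in\mathbb R^n$ and $y\in\mathbb R^{d_2}$.*

*Proof.* Since $N>2n+\kappa$, a dyadic decomposition reduces this to the sublevel set bound
$$\big|\{|\Psi_\theta-(\omega,0,y)|\le\lambda\}\big|\lesssim\lambda^{2n+\kappa}. \tag{2.1}$$
The domain is bounded, so only small $\lambda$ matter. By compactness of $\Omega$, it suffices to prove (2.1) on a small ball about each point $p_0=(0,0,x_0)$ with $x_0\in\Omega$, for all $\theta$ near $0$.

If $x_0\notin T_1^\perp$, the second component of $\Psi_\theta$ is bounded away from zero near $p_0$. The sublevel set is then empty for small $\lambda$.

Suppose $x_0\in T_1^\perp$, and let $(\dot\xi,\dot\eta,\dot x)\in\ker D\Psi_0(p_0)$. The first component gives
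$$v:=D\gamma_1(0)\dot\xi=D\gamma_2(0)\dot\eta\in V.$$
The third gives $\dot x\in T_2^\perp$, and the second gives
$$\mathrm{II}_1^{x_0}(v,v')+\dot x\cdot v'=0\qquad\text{for all }v'\in T_1. \tag{2.2}$$
For $v'\in V$ we have $\dot x\cdot v'=0$. So $v$ lies in the null space of $\mathrm{II}_1^{x_0}|_{V\times V}$, which has dimension at most $m-\kappa$ by (C). If $v=0$, then $\dot\xi=0$ and $\dot\eta=0$, and (2.2) gives $\dot x\in T_1^\perp\cap T_2^\perp=\{0\}$. Hence the kernel has dimension at most $m-\kappa$.

The domain has dimension $d_1+d_2+n=2n+m$. Therefore $D\Psi_0(p_0)$ is injective on some subspace $\Pi$ of dimension $2n+\kappa$. Since $D\Psi_\theta(p)$ is continuous in $(\theta,p)$, we have
$$|\Psi_\theta(p)-\Psi_\theta(p')|\gtrsim|p-p'|$$
whenever $\theta$ is small, $p,p'$ lie in a small ball about $p_0$, and $p-p'\in\Pi$. Within that ball, the sublevel set meets each translate of $\Pi$ in a set of diameter $O(\lambda)$. Fubini's theorem gives (2.1). ∎

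Fix $U_1,U_2$ so that Lemma 4 holds, and also holds with the indices $1,2$ interchanged. Take real $\chi_j\in C_c^\infty(U_j)$ equal to $1$ near $0$, and define
$$E_jf(z)=\int e^{2\pi iz\cdot\gamma_j(\xi)}\chi_j(\xi)f(\xi)\,d\xi,\qquad E_j^*u=\chi_j\cdot(\hat u\circ\gamma_j).$$
By compactness, $S_1$ and $S_2$ can be split into finitely many pieces so that each pair of pieces lies in one such pair of charts, in the region where $\chi_j=1$. It therefore suffices to prove the upper bounds in Theorems 1 and 3 for $E_1,E_2$.

From now on $F,G$ denote bounded Borel functions with compact support. Define $B_F:L^2(U_2)\to L^2(U_1)$ by
$$B_Fg=E_1^*(F\,E_2g),\qquad\text{so that}\qquad\langle B_Fg,f\rangle=\int F\,E_2g\,\overline{E_1f}.$$
Clearly $\|B_F\|\lesssim\|F\|_1$. The adjoint $B_F^*=E_2^*\bar FE_1$ has the same form, with the two surfaces interchanged.

For all $\rho>0$ and $z_0\in\mathbb R^n$ we have the trace inequality
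$$\int_{U_j}|\hat u(\gamma_j(\xi))|^2d\xi\lesssim\rho^{k_j}\int|u(z)|^2\Big(1+\frac{|z-z_0|}\rho\Big)^ndz. \tag{2.3}$$
Indeed, in the coordinates $z=O_j(x,t)$, Minkowski's inequality and Plancherel's theorem give
$$\|\hat u\circ\gamma_j\|_{L^2(U_j)}\le\int_{\mathbb R^{k_j}}\|u(\cdot,t)\|_2\,dt,$$
and (2.3) follows by Cauchy–Schwarz in $t$.

By duality, $\|E_jf\|_{L^2(B(z_0,\ell))}\lesssim\ell^{k_j/2}\|f\|_2$. Hence
$$\|B_F\|\lesssim\ell^k\|F\|_\infty\quad\text{if $F$ vanishes outside a ball of radius }\ell>0. \tag{2.4}$$

## 3. A bilinear dispersive estimate

For bounded operators $P,P'$ between the same two Hilbert spaces, put
$$\beta(P,P')=\max\big(\|P^*P'\|,\ \|PP'^*\|\big).$$
This quantity is symmetric, subadditive in each argument, and at most $\|P\|\|P'\|$.

**Proposition 5.** *If the supports of $F$ and $G$ are at distance at least $\Delta>0$, then*
$$\beta(B_F,B_G)\lesssim \Delta^{-\kappa/2}\|F\|_2\|G\|_2.$$

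*Proof.* By the symmetry between the two surfaces, it suffices to bound $\|B_G^*B_F\|$.

For half-open dyadic cubes $Q,Q'$ of the same side $R$, write $Q\sim Q'$ if their closures are disjoint but the closures of their parents meet. The sets $Q\times Q'$ with $Q\sim Q'$ partition the complement of the diagonal in $\mathbb R^n\times\mathbb R^n$. Each $Q$ has $O(1)$ partners $Q'$, and $Q'-Q\subset R\Omega$. We will prove
$$|\langle B_Fg,B_Gg'\rangle|\lesssim R^{-\kappa/2}\|F\|_2\|G\|_2 \tag{3.1}$$
when $\|g\|_2=\|g'\|_2=1$, $F$ vanishes outside $Q$, $G$ vanishes outside $Q'$, and $Q\sim Q'$. The proposition follows by summing over the pairs of side $R$ with Cauchy–Schwarz, and then over dyadic $R\ge\Delta/(4\sqrt n)$.

For $R<1$, (3.1) follows from $\|B_F\|\lesssim\|F\|_1$. Let $R\ge1$, and choose a power of two $\rho$ with $R\le\rho^2\le2R$. The letters $I,J$ will denote dyadic cubes of side $\rho$ in $Q\cup Q'$, with centers $z_I,z_J$.

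Fix a real Schwartz function $\psi$ with $\psi\ge1$ on $[-\frac12,\frac12]^n$ and $\hat\psi$ supported in the unit ball. For multi-indices $\alpha$, put
$$\psi_I(z)=\psi\Big(\frac{z-z_I}\rho\Big),\qquad p_I^\alpha(z)=\Big(\frac{z-z_I}\rho\Big)^\alpha,\qquad w_j(\xi,z)=\Big(1+\frac{|D\gamma_j(\xi)^Tz|}\rho\Big)^{-N}.$$
The weight $w_j$ is even in $z$. It changes by at most a constant factor when $z$ moves by $O(\rho)$.

**Step 1: integration by parts.** Suppose $u,u'$ are integrable against every polynomial. We claim that, for all $I,J$,
$$|\langle E_j^*u,E_j^*u'\rangle|\lesssim\sum_{|\alpha|,|\alpha'|\le N}\int_{U_j}w_j(\xi,z_J-z_I)\,\big|\widehat{p_I^\alpha u}(\gamma_j(\xi))\big|\,\big|\widehat{p_J^{\alpha'}u'}(\gamma_j(\xi))\big|\,d\xi. \tag{3.2}$$

Write $\hat u(\zeta)=e^{-2\pi iz_I\cdot\zeta}A(\zeta)$ and $\widehat{u'}(\zeta)=e^{-2\pi iz_J\cdot\zeta}A'(\zeta)$. The inner product equals $\int e^{i\varphi}\Theta\,d\xi$, where
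$$\varphi=2\pi(z_J-z_I)\cdot\gamma_j,\qquad \Theta=\chi_j^2\cdot(A\overline{A'})\circ\gamma_j.$$
Let $\tilde\partial=\rho^{-1}\nabla_\xi$ and $h=\tilde\partial\varphi$. Since $|z_J-z_I|\lesssim\rho^2$, every $\tilde\partial$-derivative of $h$ of positive order is $O(1)$. The operator
$$(1+|h|^2)^{-1}(1-ih\cdot\tilde\partial)$$
fixes $e^{i\varphi}$. Its coefficients and all their $\tilde\partial$-derivatives are $O((1+|h|)^{-1})$. Integrating by parts $N$ times gives
$$\Big|\int e^{i\varphi}\Theta\,d\xi\Big|\lesssim\int(1+|h|)^{-N}\sum_{|\alpha|\le N}|\tilde\partial^\alpha\Theta|\,d\xi.$$
Now (3.2) follows from the chain rule, the bound $\rho\ge1$, and the identity $\rho^{-|\alpha|}|\partial^\alpha A|=(2\pi)^{|\alpha|}|\widehat{p_I^\alpha u}|$, together with its analogue for $A'$.

**Step 2: a weighted $L^2$ bound.** For any numbers $W_J\ge0$ and any $g\in L^2$, we claim that
$$\sum_JW_J\|\psi_JE_2g\|_2^2\lesssim\rho^{k_2}\Lambda\|g\|_2^2,\qquad \Lambda:=\sup_{\theta\in U_2,\ z\in\mathbb R^n}\sum_JW_J\,w_2(\theta,z_J-z). \tag{3.3}$$

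Given $u_J\in L^2(\mathbb R^n)$, let $H_J=\sum_{|\alpha|\le N}|\widehat{p_J^\alpha\psi_Ju_J}\circ\gamma_2|$. By (2.3), $\int_{U_2}H_J^2\lesssim\rho^{k_2}\|u_J\|_2^2$. Using (3.2) and the inequality $2(W_IW_J)^{1/2}H_IH_J\le W_JH_I^2+W_IH_J^2$, we obtain
$$\Big\|\sum_JW_J^{1/2}E_2^*(\psi_Ju_J)\Big\|_2^2\lesssim\sum_{I,J}\int_{U_2}w_2(\theta,z_J-z_I)\,W_J\,H_I(\theta)^2\,d\theta\lesssim\rho^{k_2}\Lambda\sum_I\|u_I\|_2^2.$$
This is the dual form of (3.3).

**Step 3: Cauchy–Schwarz.** Put $v=E_2g$ and $v'=E_2g'$. Expand $F=\sum_{I\subset Q}F1_I$ and $G=\sum_{J\subset Q'}G1_J$, and apply (3.2) with $j=1$ to each pair $I,J$. The left side of (3.1) is then bounded by $O(1)$ sums of the form
$$\mathcal S=\sum_{I\subset Q,\ J\subset Q'}\int_{U_1}w_1(\xi,z_J-z_I)\,\big|\widehat{F_I\psi_Iv}(\gamma_1(\xi))\big|\,\big|\widehat{G_J\psi_Jv'}(\gamma_1(\xi))\big|\,d\xi.$$
Here $F_I=F1_I\,p_I^\alpha/\psi_I$ and $G_J=G1_J\,p_J^{\alpha'}/\psi_J$, so $|F_I|\le|F|1_I$ and $|G_J|\le|G|1_J$.

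The Fourier transforms of $\psi_Iv$ and $\psi_Jv'$ are supported in the closed $\rho^{-1}$-neighborhood $\mathcal N$ of $\gamma_2(\operatorname{supp}\chi_2)$. Writing the Fourier transform of a product as a convolution, we get
$$\big|\widehat{F_I\psi_Iv}(\zeta)\big|\le\|\psi_Iv\|_2\Big(\int|\widehat{F_I}(\omega)|^2\,1_{\mathcal N}(\zeta-\omega)\,d\omega\Big)^{1/2},$$
and similarly for $G_J\psi_Jv'$.

Insert these bounds into $\mathcal S$ and apply Cauchy–Schwarz, *grouping $F_I$ with $v'$ and $G_J$ with $v$*. This gives $\mathcal S^2\le\mathcal S_1\mathcal S_2$, where
$$\mathcal S_1=\sum_{I\subset Q}\int|\widehat{F_I}(\omega)|^2\sum_{J\subset Q'}W_J^{I,\omega}\,\|\psi_Jv'\|_2^2\,d\omega,$$
$$W_J^{I,\omega}=\int_{U_1}1_{\mathcal N}(\gamma_1(\xi)-\omega)\,w_1(\xi,z_J-z_I)\,d\xi.$$
The sum $\mathcal S_2$ is the same expression with $(Q,F,v)$ and $(Q',G,v')$ interchanged.

**Step 4: the geometric bound.** Fix $I\subset Q$, $\omega\in\mathbb R^n$, $\theta\in U_2$ and $z\in\mathbb R^n$. We estimate
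$$\Lambda'=\sum_{J\subset Q'}W_J^{I,\omega}\,w_2(\theta,z_J-z).$$
Since $\gamma_2$ is Lipschitz on the ball $U_2$,
$$1_{\mathcal N}(\zeta)\lesssim\rho^{d_2}\int_{U_2}(1+\rho|\zeta-\gamma_2(\eta)|)^{-N}d\eta.$$
The weights are essentially constant at scale $\rho$. So we may replace $z_J$ by a variable $z'$, and the sum over $J$ by $\rho^{-n}\int_{Q'}dz'$. Substitute $z'=z_I+Rx$, noting that $x\in\Omega$ and $\rho/2\le R/\rho\le\rho$. With $y=R^{-1}D\gamma_2(\theta)^T(z-z_I)$, Lemma 4 gives
$$\Lambda'\lesssim\rho^{n+d_2}\int_{U_1\times U_2\times\Omega}\big(1+\rho|\Psi_\theta-(\omega,0,y)|\big)^{-N}\lesssim\rho^{n+d_2-2n-\kappa}=\rho^{-k_2-\kappa}.$$
By (3.3), the sum over $J$ in $\mathcal S_1$ is $O(\rho^{-\kappa})$, uniformly in $I$ and $\omega$. Plancherel's theorem then gives $\mathcal S_1\lesssim\rho^{-\kappa}\|F\|_2^2$. Likewise $\mathcal S_2\lesssim\rho^{-\kappa}\|G\|_2^2$. This proves (3.1). ∎

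## 4. An almost orthogonality lemma

Call a pair of Borel sets $(X,Y)$ in a Euclidean space *$\delta$-separated at radius $\ell$* if, for some point $z$,
$$X\subset B(z,\ell),\qquad Y\cap B(z,(1+\delta)\ell)=\emptyset.$$

**Lemma 6.** *For every dimension $e\ge1$ and every $\vartheta>0$ there are $\delta\in(0,1)$ and $C<\infty$ with the following property.*

*Let $\mu$ be a finite, absolutely continuous measure on $\mathbb R^e$. Let $X\mapsto P(X)$ be a finitely additive map from Borel sets to bounded operators between two Hilbert spaces. Suppose that:*

1. *for some finite $A$, we have $\|P(X)\|\le A\mu(X)^\vartheta$ for all $X$;*
2. *$\beta(P(X),P(Y))\le M^2\mu(X\cup Y)^{2\vartheta}$ for all $\delta$-separated pairs $(X,Y)$.*

*Then $\|P(X)\|\le CM\mu(X)^\vartheta$ for all $X$.*

*Proof.* We first note that any two operators satisfy
$$\|P+P'\|^2\le\max(\|P\|,\|P'\|)^2+3\beta(P,P'). \tag{4.1}$$
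Indeed, $\|P+P'\|^2\le\|P^*P+P'^*P'\|+2\beta(P,P')$. Applying $\|\mathcal C^*\mathcal C\|=\|\mathcal C\mathcal C^*\|$ to the column operator $\mathcal C=\binom{P}{P'}$ gives
$$\|P^*P+P'^*P'\|=\left\|\begin{pmatrix}PP^*&PP'^*\\P'P^*&P'P'^*\end{pmatrix}\right\|\le\max(\|P\|,\|P'\|)^2+\beta(P,P').$$

Choose $K$ so that a ball of radius $4$ in $\mathbb R^e$ is covered by $K$ balls of radius $1$. Define $c>0$ by $1-c=(1-\frac1{2K})^\vartheta$. Choose an integer $L$ with $L^{-\vartheta}\le c/2$, and put $\delta=\frac1{2L}$. Let $A$ be the least constant in hypothesis 1.

Let $Z$ be a Borel set with $\mu(Z)>0$, and put $h(\ell)=\sup_z\mu(Z\cap B(z,\ell))$. By absolute continuity, $h(\ell)\to0$ as $\ell\to0$. Also $h(\ell)\to\mu(Z)$ as $\ell\to\infty$. So for some $\ell$,
$$h(\ell/2)\le\frac{\mu(Z)}{2K}<h(\ell).$$
Hence there is a point $z$ with
$$\mu(Z\cap B(z,\ell))>\frac{\mu(Z)}{2K},\qquad \mu(Z\cap B(z,2\ell))\le Kh(\ell/2)\le\frac{\mu(Z)}2.$$

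Divide $B(z,2\ell)\setminus B(z,\ell)$ into $L$ concentric shells of width $\ell/L$. One of them meets $Z$ in a set $Z_0$ with $\mu(Z_0)\le\mu(Z)/L$. Let $X$ and $Y$ be the parts of $Z$ inside and outside that shell. The pair $(X,Y)$ is $\delta$-separated, and each of $X,Y$ has measure at most $(1-\frac1{2K})\mu(Z)$. By (4.1),
$$\|P(Z)\|\le\|P(X)+P(Y)\|+\|P(Z_0)\|\le\Big((1-c)A+\sqrt3M+\frac c2A\Big)\mu(Z)^\vartheta.$$
Taking the supremum over $Z$ gives $A\le(1-\frac c2)A+\sqrt3M$. Since $A$ is finite, $A\le2\sqrt3M/c$. ∎

## 5. The strong endpoint and mixed norms

Let $r$ be the exponent dual to $q_0$, and define $\epsilon>0$ as follows:
$$r=2+\frac\kappa{2k},\qquad\epsilon=k\Big(1-\frac2r\Big)=\frac\kappa{2r}.$$

**Lemma 7.** *Suppose $F$ vanishes outside $B(z,\ell)$ and $G$ vanishes on $B(z,\ell')$, where $\ell'\ge(1+\delta)\ell$ and $\delta>0$. Then*
$$\beta(B_F,B_G)\lesssim_\delta(\ell/\ell')^\epsilon\,\|F\|_r\|G\|_r.$$

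*Proof.* First suppose that $G$ vanishes outside the annulus $B(z,2R)\setminus B(z,R)$, where $R\ge\ell'$. This annulus is at distance at least $\delta R/(1+\delta)$ from $B(z,\ell)$.

For unit vectors $g,g'$ we have $\langle B_Fg,B_Gg'\rangle=\int(\mathcal KF)\bar G$, where
$$\mathcal KF=\overline{E_2g'}\cdot E_1E_1^*(F\,E_2g).$$
Regard $\mathcal K$ as a linear operator from functions on the ball to functions on the annulus. Proposition 5 and (2.4) give
$$\|\mathcal K\|_{L^2\to L^2}\lesssim_\delta R^{-\kappa/2},\qquad\|\mathcal K\|_{L^\infty\to L^1}\lesssim(\ell R)^k.$$
By the Riesz–Thorin theorem,
$$\|\mathcal K\|_{L^r\to L^{r'}}\lesssim_\delta R^{-\kappa/r}(\ell R)^{k(1-2/r)}=(\ell/R)^\epsilon.$$
This bounds $\|B_F^*B_G\|$. Interchanging the surfaces bounds $\|B_FB_G^*\|$. For general $G$, sum over $R=2^i\ell'$, $i\ge0$. ∎

Now fix $F$ and apply Lemma 6 on $\mathbb R^n$ with
$$P(X)=B_{F1_X},\qquad d\mu=|F|^rdz,\qquad\vartheta=1/r.$$
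Hypothesis 1 holds because $\|P(X)\|\lesssim\|F1_X\|_1\le|\operatorname{supp}F|^{1/r'}\mu(X)^{1/r}$. By Lemma 7, hypothesis 2 holds with $M\lesssim1$, independently of $F$. Therefore
$$\|B_F\|\lesssim\|F\|_r. \tag{5.1}$$
By duality, this is the endpoint estimate $\|E_1f\,E_2g\|_{q_0}\lesssim\|f\|_2\|g\|_2$.

**Proof of Theorem 3.** Plancherel's theorem gives $\|E_jf(\cdot,t)\|_2\lesssim\|f\|_2$ for every $t$. Hence $\|B_F\|\lesssim\|F\|_{L^1_tL^\infty_x}$.

Suppose $F$ vanishes unless $|t-t_0|<\ell$, and $G$ vanishes unless $R\le|t-t_0|<2R$, where $R\ge(1+\delta)\ell$. Between these two regions, the operator $\mathcal K$ above maps $L^1_tL^\infty_x$ to $L^\infty_tL^1_x$ with norm $O(1)$. By Proposition 5, it maps $L^2$ to $L^2$ with norm $O_\delta(R^{-\kappa/2})$. The same holds with the surfaces interchanged. Mixed norm interpolation, with weight $2/b'$ on the $L^2$ bound, gives
$$\beta(B_F,B_G)\lesssim_\delta R^{-\kappa/b'}\|F\|_{L^b_tL^{b'}_x}\|G\|_{L^b_tL^{b'}_x}.$$
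The relation between $a$ and $b$ says that $k(\frac1b-\frac1{a'})=\frac\kappa{2b'}>0$. So Hölder's inequality in $t$ yields
$$\beta(B_F,B_G)\lesssim_\delta(\ell/R)^{\kappa/(2b')}\|F\|_{L^{a'}_tL^{b'}_x}\|G\|_{L^{a'}_tL^{b'}_x}.$$
This is summable over $R=2^i(1+\delta)\ell$, $i\ge0$.

For arbitrary $F$, apply Lemma 6 on $\mathbb R^k$ with
$$P(X)=B_{F1_X(t)},\qquad d\mu=\|F(\cdot,t)\|_{b'}^{a'}\,dt,\qquad\vartheta=1/a'.$$
Hypothesis 1 follows from Hölder's inequality as before, and we have just verified hypothesis 2 with $M\lesssim1$. Thus $\|B_F\|\lesssim\|F\|_{L^{a'}_tL^{b'}_x}$. Duality finishes the proof. ∎

## 6. The Lorentz estimate

For $R>0$, call $F$ an *$R$-atom* if
$$|F|\le R^{-k},\qquad|\{F\ne0\}|\le R^{kr}.$$
An atom has $\|F\|_r\le1$, so $\|B_F\|\lesssim1$ by (5.1). We show that atoms at different scales give almost orthogonal operators, even when their supports overlap.

**Lemma 8.** *If $F$ is an $R$-atom, $G$ is an $R'$-atom and $R'\le R$, then*
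$$\beta(B_F,B_G)\lesssim(R'/R)^{\epsilon/(12r)}.$$

*Proof.* Put
$$\lambda=(R'/R)^{1/3},\qquad\rho=R'/\lambda=\lambda^2R,\qquad\tau=\lambda^{\epsilon/2}.$$
Define $\mu(X)=(R')^{-kr}|X\cap\{G\ne0\}|$. Then $\mu(\mathbb R^n)\le1$. Since $kr=2k+\kappa/2$,
$$\|G1_X\|_r\le\mu(X)^{1/r},\qquad\|G1_X\|_2\le(R')^{\kappa/4}\mu(X)^{1/2}. \tag{6.1}$$
Tile $\mathbb R^n$ by cubes $Q$ of side $\rho$. Call $Q$ *heavy* if $\mu(Q)>\tau$, and *light* otherwise.

*Heavy cubes.* There are at most $1/\tau$ of them. Let $Q$ be one, with center $z$, so that $Q\subset B(z,n\rho)$. Write $F=F'+F''$, where $F'=F1_{B(z,2n\lambda R)}$. By (2.4),
$$\|B_{F'}\|\lesssim\lambda^k\le\lambda^\epsilon.$$
Lemma 7, with $\ell/\ell'=\lambda/2$, gives $\beta(B_{F''},B_{G1_Q})\lesssim\lambda^\epsilon$. Since $\|B_{G1_Q}\|\lesssim1$, we conclude that $\beta(B_F,B_{G1_Q})\lesssim\lambda^\epsilon$. The heavy cubes therefore contribute $O(\lambda^\epsilon/\tau)=O(\tau)$ in total.

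*Light cubes.* Let $G_0$ and $\mu_0$ be the restrictions of $G$ and $\mu$ to the union of the light cubes. We apply Lemma 6 to $P(X)=B_{G_01_X}$ and $\mu_0$, with $\vartheta=\frac1{2r}$. Hypothesis 1 follows from (5.1), (6.1) and $\mu_0(\mathbb R^n)\le1$.

Let $(X,Y)$ be $\delta$-separated at radius $\ell$. If $\ell\le\rho$, then $X$ meets $O(1)$ cubes, so $\mu_0(X)\lesssim\tau$. Lemma 7 gives
$$\beta(P(X),P(Y))\lesssim\tau^{1/r}\mu_0(Y)^{1/r}.$$
If $\ell>\rho$, then Proposition 5 and (6.1) give
$$\beta(P(X),P(Y))\lesssim(R'/\rho)^{\kappa/2}\mu_0(X\cup Y)=\lambda^{\kappa/2}\mu_0(X\cup Y)\le\tau^{1/r}\mu_0(X\cup Y)^{1/r}.$$
So hypothesis 2 holds with $M^2\lesssim\tau^{1/r}$, and hence $\|B_{G_0}\|\lesssim\tau^{1/(2r)}$.

Adding the two contributions,
$$\beta(B_F,B_G)\lesssim\tau+\|B_F\|\|B_{G_0}\|\lesssim\tau^{1/(2r)}=(R'/R)^{\epsilon/(12r)}.\qquad∎$$

**Proof of the estimate in Theorem 1.** Normalize $F$ so that
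$$\|F\|_{r,\infty}:=\sup_{\lambda>0}\lambda\,|\{|F|>\lambda\}|^{1/r}\le2^{-k}.$$
For $i\in\mathbb Z$, let $F_i$ be the restriction of $F$ to $\{2^{-(i+1)k}<|F|\le2^{-ik}\}$. Then $F_i$ is a $2^i$-atom, so by Lemma 8,
$$\|B_{F_i}^*B_{F_{i'}}\|+\|B_{F_i}B_{F_{i'}}^*\|\lesssim2^{-\epsilon|i-i'|/(12r)}.$$
The Cotlar–Stein lemma states that $\|\sum_iP_i\|\le\sup_i\sum_{i'}\beta(P_i,P_{i'})^{1/2}$ for any finite family of operators. So the finite partial sums of $\sum_iB_{F_i}$ have norm $O(1)$. They converge to $B_F$ in norm, because $\sum_iF_i=F$ in $L^1$. We have proved
$$\Big|\int F\,E_2g\,\overline{E_1f}\Big|\lesssim\|F\|_{r,\infty}\|f\|_2\|g\|_2.$$

By Lorentz duality, $\|u\|_{q_0,1}$ is comparable to the supremum of $\int|Fu|$ over $\|F\|_{r,\infty}\le1$. By monotone convergence, bounded $F$ with compact support suffice. Hence
$$\|E_1f\,E_2g\|_{q_0,1}\lesssim\|f\|_2\|g\|_2.\qquad∎$$

## 7. Sharpness and the proof of Corollary 2

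**Sharpness in Theorem 1.** Let $\kappa=m$, so that $q_0=(n+2k)/n$. We start from the usual squashed caps, as in [1].

Take $\zeta_j$ in the interior of $S_j$. For large $R$, let $A_j^R$ be the set of points $\gamma_j(\xi)$ such that $D\gamma_j(0)\xi$ has $V$-component of size at most $R^{-1/2}$ and $V^\perp$-component of size at most $R^{-1}$. Then
$$\sigma_j(A_j^R)\approx R^{-m/2-k_{3-j}},\qquad\sigma_1(A_1^R)\,\sigma_2(A_2^R)\approx R^{-n}.$$
For a small constant $c>0$, let
$$Z_R=\{z+z':\ z\in V,\ |z|\le cR^{1/2},\ z'\in V^\perp,\ |z'|\le cR\}.$$
Its measure is $|Z_R|\approx R^{m/2+2k}=R^{nq_0/2}$. By Taylor's formula, $z\cdot(\zeta-\zeta_j)=O(c)$ for $z\in Z_R$ and $\zeta\in A_j^R$. So the $L^2$-normalized indicator functions $f_j^R$ of $A_j^R$ satisfy
$$|\mathcal E_1f_1^R\,\mathcal E_2f_2^R|\ge c'R^{-n/2}\quad\text{on }Z_R. \tag{7.1}$$
Letting $R\to\infty$ rules out $L^{q,\infty}$ for $q<q_0$.

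Moreover, $\|f_1^R\|_p\|f_2^R\|_p\approx R^{n/2-n/p}$. Thus (7.1) shows that an estimate $L^p\times L^p\to L^q$ requires
$$\frac1p+\frac{q_0}{2q}\le1. \tag{7.2}$$

For the second Lorentz index, take $L$ consecutive large integers $i$, put $R_i=4^i$, and set
$$f_j=\sum_i\pm f_j^{R_i},\qquad j=1,2,$$
with all signs independent and uniformly random. Since $\langle f_j^{R_i},f_j^{R_{i'}}\rangle\lesssim2^{-|i-i'|}$, we have $\|f_j\|_2^2\lesssim L$ for every choice of signs.

Let $u=\mathcal E_1f_1\,\mathcal E_2f_2$. Any complex numbers satisfy $\max(|w'+w|,|w'-w|)\ge|w|$. So by (7.1), at each point of $Z_{R_i}$ the inequality $|u|\ge c'2^{-in}$ holds with probability at least $\frac14$.

Let $\pi_i$ be the proportion of $Z_{R_i}$ on which this inequality holds. For some choice of signs, $\sum_i\pi_i\ge L/4$. Then $\pi_i\ge\frac18$ for at least $L/8$ indices $i$. For each such $i$, the interval $c'2^{-in-1}<\lambda<c'2^{-in}$ contributes $\gtrsim1$ to
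$$\|u\|_{q_0,s}^s\approx\int_0^\infty\big(\lambda\,|\{|u|>\lambda\}|^{1/q_0}\big)^s\,\frac{d\lambda}\lambda.$$
These intervals are disjoint. An $L^{q_0,s}$ estimate therefore forces $L^{1/s}\lesssim L$ for all $L$, so $s\ge1$. This completes the proof of Theorem 1. ∎

**Proof of Corollary 2.** As observed in [1], (1.2) implies (1.3). Indeed, (1.2) forces $\operatorname{rank}\mathbf D=k$. Suppose $u\in\ker\mathbf D$ and $Hu\perp\ker\mathbf D$. Then $Hu=\mathbf D^Tw$ for some $w$, and $\mathbf DH^{-1}\mathbf D^Tw=\mathbf Du=0$. Hence $w=0$, and so $u=0$.

Now assume (1.3). The normal vectors to the graph of $\Phi$ above $\nu$ are $x=(-D\Phi(\nu)^Tt,\,t)$ with $t\in\mathbb R^k$. So (T) says exactly that $\operatorname{rank}\mathbf D=k$. In graph coordinates, $V$ is $\ker\mathbf D$ and $\mathrm{II}^x$ is $H$. Thus (C) holds with $\kappa=m=d-k$, and
$$\frac{\kappa+4k}{\kappa+2k}=\frac{d+3k}{d+k}.$$

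Theorem 1 gives (1.1) at $(p,q)=(2,q_0)$. Bilinear interpolation with the trivial case $(p,q)=(1,\infty)$ gives the segment $\frac1p+\frac{q_0}{2q}=1$, $q\ge q_0$. Hölder's inequality on $K_j$ then allows any larger $p$.

Conversely, (7.2) is necessary, and for $p\le2$ it implies $q\ge q_0$. ∎

## References

1. J.-G. Bak, J. Lee, S. Lee, *Bilinear restriction estimates for surfaces of codimension bigger than 1*, Anal. PDE 10 (2017), 1961–1985; arXiv:1710.07537.
2. I. Bejenaru, *Optimal bilinear restriction estimates for general hypersurfaces and the role of the shape operator*, Int. Math. Res. Not. (2017); arXiv:1601.01000.
3. A. Benedek, R. Panzone, *The spaces $L^P$, with mixed norm*, Duke Math. J. 28 (1961).
4. T. Candy, *Multi-scale bilinear restriction estimates for general phases*, Math. Ann. 375 (2019).
5. M. Christ, A. Kiselev, *Maximal functions associated to filtrations*, J. Funct. Anal. 179 (2001).
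6. S. Har-Peled, *A simple proof of the existence of a planar separator*, arXiv:1105.0103.
7. J. Lee, *Endpoint estimates for bilinear oscillatory integral operators related to restriction to the cone*, Trans. Amer. Math. Soc. 363 (2011).
8. J. Lee, *An endpoint estimate of the bilinear paraboloid restriction operator*, arXiv:2106.15619.
9. S. Lee, *Bilinear restriction estimates for surfaces with curvatures of different signs*, Trans. Amer. Math. Soc. 358 (2006).
10. S. Lee, A. Vargas, *Sharp null form estimates for the wave equation*, Amer. J. Math. 130 (2008).
11. S. Lee, A. Vargas, *Restriction estimates for some surfaces with vanishing curvatures*, J. Funct. Anal. 258 (2010).
12. C. Oh, *An improved bilinear restriction estimate for the paraboloid in $\mathbb R^3$*, Math. Z. 303 (2023).
13. T. Tao, *Endpoint bilinear restriction theorems for the cone, and some sharp null form estimates*, Math. Z. 238 (2001).
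14. T. Tao, *A sharp bilinear restriction estimate for paraboloids*, Geom. Funct. Anal. 13 (2003).
15. F. Temur, *An endline bilinear cone restriction estimate for mixed norms*, Math. Z. 273 (2013).
16. A. Vargas, *Restriction theorems for a surface with negative curvature*, Math. Z. 249 (2005).
17. T. Wolff, *A sharp bilinear cone restriction estimate*, Ann. of Math. 153 (2001).
18. J. U. Yang, *An endline bilinear restriction estimate for paraboloids*, arXiv:2202.13905.
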